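# Resurgence and Borel summability of WKB solutions in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear differential system of any rank with a large parameter, a smooth spectral curve and generic poles. We prove that its WKB solutions and Voros symbols have endlessly continuable Borel transforms and are Borel summable in all but countably many directions. The main tool is a nonlinear Ramis–Sibuya theorem, which also proves the resurgence conjecture of Kontsevich and Soibelman for analytic stability data.

## 1. Introduction

### 1.1 The main theorem

Write $\eta=1/\hbar$. The Borel transform of $\hat g=\sum_{k\ge0} g_k\eta^{-k}$ is $\mathcal B\hat g=\sum g_k\xi^k/k!$. Its Borel sum in direction $\theta$ is $\eta\int_0^{e^{i\theta}\infty}e^{-\xi\eta}\mathcal B\hat g\,d\xi$.

We call $\hat g$ **summably resurgent** if $\mathcal B\hat g$ converges near $0$ and has the following properties.

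* **(R1)** For every $L$ there is a finite set such that $\mathcal B\hat g$ continues analytically along every polygonal path of length less than $L$ that starts at $0$ and afterwards avoids this set. This is endless continuability.
* **(R2)** There is a closed discrete set $\Omega\subset\mathbb C$ with $0\notin\Omega$ such that $\mathcal B\hat g$ is holomorphic off the cuts $[1,\infty)\omega$, $\omega\in\Omega$.
* **(R3)** There are constants $M,R$ such that $\int_0^\infty|\mathcal B\hat g(se^{i\theta})|^2e^{-2Rs}ds\le M$ for every direction $\theta$ along which $\mathcal B\hat g$ continues analytically.

For all but countably many $\theta$, the Borel sum then converges absolutely on $\operatorname{Re}(e^{i\theta}\eta)>R$. We say that the *first singularities* lie in a given set if $\Omega$ can be chosen inside it.

Let $C=\bar C\setminus D$, where $\bar C$ is a compact Riemann surface and $D$ is finite. On a holomorphic bundle of rank $n\ge2$ over $C$, consider a system given in local trivializations by
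$$\hbar\,dY+A(x,\hbar)Y=0. \tag{1}$$
Here $A$ is a matrix of holomorphic 1-forms, holomorphic for $|\hbar|\le\hbar_0$. The spectral curve is
$$\Sigma=\{\det(\lambda-A(x,0))=0\}\subset T^*C.$$
*Turning points* are the points of $C$ where two eigenvalues $\lambda_i$ coincide. We assume:

* **(H1)** The equation of $\Sigma$ has nonzero differential along $\Sigma$. Ramification of any order is allowed.
* **(H2)** Over a punctured neighbourhood of each point of $D$, the eigenvalues are distinct and there is a nowhere zero holomorphic eigenvector field on $\Sigma$ with the following property. In the resulting basis, and in a coordinate $z$ on a finite ramified cover,
$$A=z^{-d-1}\big(\Lambda(z)+\hbar B(z,\hbar)\big)dz,\qquad d\ge0,$$
where $\Lambda$ and $B$ are holomorphic at $z=0$, $\Lambda$ is diagonal, and $\Lambda(0)$ has distinct entries.

Examples include $\hbar^n\psi^{(n)}=P(x)\psi$ for any nonconstant polynomial $P$ with simple zeros, and the Berk–Nevins–Roberts equation [BNR]. Fuchsian systems are included when the spectral curve is smooth and every residue has distinct eigenvalues.

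Let $\wp$ be a path in $\Sigma$ from $a_0$ to $a$ whose projection avoids the turning points. Fix a linear form $\nu$ on the initial fibre that is nonzero on the eigenline of $a_0$. Along $\wp$ there is a unique formal solution
$$e^{-\eta\int_\wp\lambda}\hat A_\wp,\qquad \hat A_\wp\in\mathbb C^n[[\eta^{-1}]],$$
with $\nu(\hat A)=1$ at $a_0$. This is the *WKB solution*. For closed $\wp$, the series $\nu(\hat A_\wp)$ is the *Voros symbol* with its exponential factor removed.

Let $\Pi$ be the group of periods of $\lambda$ on $\Sigma$. Let $\Pi(a)\supset\Pi$ be the set of integrals of $\lambda$ over integral 1-chains with boundary $a'-a$, where $a'$ lies in the same fibre as $a$.

**Theorem 1.** Assume (H1) and (H2).

1. Every component of $\hat A_\wp$ is summably resurgent, with first singularities in $\Pi(a_0)\cup\Pi(a)$.
2. Every Voros symbol is summably resurgent, with first singularities in $\Pi$.
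3. Suppose that $\mathcal B\hat A_\wp$ continues along a fixed ray for all endpoints $a$ in a small disc. Then the Borel-summed WKB solution is a holomorphic solution of (1) on that disc.

Fix $\theta$ that is not the phase of a nonzero period. The condition that $\Pi(a)$ meet $e^{i\theta}\mathbb R_{>0}$ defines countably many real curves. These are the Stokes curves issuing from ordinary and virtual turning points in the sense of Aoki, Kawai and Takei [AKT1]. Theorem 1 gives Borel summability whenever $a_0$ and $a$ lie off these curves.

### 1.2 Previous results

Resurgence of WKB solutions was conjectured for Schrödinger equations by Voros [V] and Écalle [E]. Nikolaev [Ni] proved it for Schrödinger equations on Riemann surfaces with simple zeros, allowing also simple poles. He proved summability in nonsingular directions other than the phases of divergent trajectories. Earlier summability results in rank two are due to Koike and Schäfke, among others.

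In rank at least three, Gevrey estimates are known [Si]. Special equations can be studied by integral transforms [AKT2]. Nemes [Ne] proved summability for characteristic equations $\lambda^n=f(x)$, on domains that contain with each point an infinite sector of opening $(n-2)\pi/n$ free of turning points. The new Stokes curves of [BNR] do not appear in his analysis.

In general, endless continuability and Laplace transformability are Conjectures 16.5 and 16.6 of Kuwagaki [Ku]. The problem is also recorded in [HN, §1.4] and [KT]. Under (H1) and (H2), Theorem 1 proves the first conjecture, and the second along rays. It makes no assumption on the Stokes graph, which may be infinite or dense.

We do not treat singular spectral curves or poles violating (H2). We also do not determine which of the candidate singularities actually occur. That is the finer prediction made by spectral networks [GMN].

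Our second result is Theorem 2 below. It proves Conjecture 4.2.1 of Kontsevich and Soibelman [KS], which they checked in examples and proposed as an explanation of WKB resurgence.

### 1.3 Method

The starting point is the two-level Ramis–Sibuya argument of Lastra and Malek [LM, §6.1]. They construct actual solutions on sectors in the parameter and split the cocycle of differences into two parts. Summability follows where the obstructing part is absent over a sufficiently wide sector.

We split the cocycle by the phases of its exponentials, where they split it by exponential order. This lets us remove it over an entire half-plane. Since the cocycle is a series in the sectorial functions themselves, the Borel singularities reproduce functions of the same class, as in Écalle's bridge equation. The splitting is related to the factorization of analytic automorphisms in [KS].

To apply this to (1), we use a discrete variant of the abelianization of [GMN], organized as in discrete Morse theory.

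Throughout, $c$ and $M$ denote small and large positive constants.

## 2. A nonlinear Ramis–Sibuya theorem

Let $\Gamma$ be a free abelian group with a basis $\mathcal I$ of any cardinality, and let $|\cdot|$ be its $\ell^1$ norm. Let $Z:\Gamma\to\mathbb C$ be a homomorphism bounded on $\mathcal I$. A *series* is a formal sum $\sum_{\mu\in\Gamma} c_\mu X^\mu$.

A family of series is *admissible* on a sector or ray $V$ if there are $c,M$ such that every member satisfies:

* **(A1)** If $c_\mu\ne0$, then $\mu\neq0$ and $\operatorname{Re}(Z_\mu\eta)\ge c|\mu||\eta|$ on $V$.
* **(A2)** $\sum|c_\mu|e^{-M|\mu|}\le M$.
* **(A3)** For each $L$, only finitely many $\mu$ with $|\mu|\le L$ occur.

Exponents satisfying (A1) obey $\sum|\mu_i|\le M|\sum\mu_i|$. Hence admissibility is preserved by sums, products, and substitution into convergent power series without constant term.

An additive map $F$ from $\Gamma$ to series is admissible if the family $(F(\alpha))_{\alpha\in\mathcal I}$ is. It defines a substitution $F^*X^\mu=X^\mu e^{F(\mu)}$. Substitutions compose by $S^*F^*=(S+S^*F)^*$.

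A *good covering* is a finite, counterclockwise cyclic family of closed sectors $E_p$, truncated to large $|\eta|$, that covers all directions. Only consecutive sectors meet, and $V_p=E_{p-1}\cap E_p$ has nonempty interior.

**Theorem 2.** Let $f_p(\gamma)$ be holomorphic functions on $E_p$ that are additive in $\gamma$, have limits at infinity, and satisfy $|f_p(\gamma)|\le M_0|\gamma|$. Put $X_p^\gamma=e^{-Z_\gamma\eta+f_p(\gamma)}$. Suppose that
$$f_p(\gamma)-f_{p-1}(\gamma)=F_p(\gamma)(X_{p-1})\quad\text{on }V_p, \tag{2}$$
with $F_p$ admissible on $V_p$.

Then the $f_p(\gamma)$ have a common asymptotic expansion $\hat f(\gamma)$. For every $P$ holomorphic near the limiting values, the series
$$\hat g=P\big(\hat f(\gamma_1),\dots,\hat f(\gamma_k)\big)$$
is summably resurgent.

Call $\mathcal M\subset\Gamma$ *invariant* if every $F_p^*X^\gamma$ with $\gamma\in\mathcal M$ is supported in $\mathcal M$. If each $\gamma_l$ belongs to an invariant set $\mathcal M_l$, the first singularities of $\hat g$ lie in $\bigcup_l Z(\mathcal M_l-\gamma_l)$.

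**Corollary** (Conjecture 4.2.1 of [KS]). Let $s$ be a germ of an analytic section of the torus bundle attached to analytic stability data. In the canonical formal trivialization, the Taylor series of every character of $s$ is resurgent.

*Proof.* Here $\Gamma$ has finite rank. The bundle is glued over sectors by automorphisms
$$X^\gamma\mapsto X^\gamma\Big(1+\sum c_\mu X^\mu\Big),$$
conjugated by the translation $e^{-Z\eta}$. The coefficients grow at most exponentially. The exponents lie in a closed convex cone on which $\operatorname{Re}(Z_\mu\eta)>0$ away from the origin. The logarithms are therefore admissible, and a section is a family $e^{f_p}$ satisfying (2). ∎

We first prove a lemma on Laplace transforms. Write $\mathbb H_\theta=\{\operatorname{Re}(e^{i\theta}\eta)\ge R\}$, where $R$ is enlarged as needed. For $g$ bounded and holomorphic on $\mathbb H_\theta$, put
$$\Phi_g(\xi)=\frac1{2\pi i}\int_{e^{-i\theta}(R+i\mathbb R)}e^{\xi\eta}g(\eta)\frac{d\eta}{\eta^2},\qquad \xi\in e^{i\theta}\mathbb R .$$
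This function is continuous and vanishes on the negative half of the line.

**Lemma 3.** Let $\theta<\theta'<\theta+\pi/2$. Let $g$ and $g'$ be bounded and holomorphic on $\mathbb H_\theta$ and $\mathbb H_{\theta'}$ respectively. Suppose $g-g'=O(e^{-L|\eta|})$ along $e^{-i\theta}\mathbb R_+$. Then there is a holomorphic function on the wedge $\theta<\arg\xi<\theta'$, $0<|\xi|<L$, with continuous boundary values $\Phi_g$ and $\Phi_{g'}$ on its two sides.

*Proof.* Fix $\eta_0$ far out on $e^{-i\theta}\mathbb R_+$, and set
$$I_g(\xi)=\frac1{2\pi i}\int_{\eta_0}^\infty e^{\xi\eta}g\,\frac{d\eta}{\eta^2}.$$
Rotating the integration ray inside $\mathbb H_\theta$ continues $I_g$ to $\mathbb C\setminus e^{i\theta}\mathbb R_+$. It has continuous boundary values on the slit, and its jump is $\Phi_g$. The same holds for $g'$ and $\theta'$.

The integral $I_{g-g'}$ along $e^{-i\theta}\mathbb R_+$ is holomorphic on $|\xi|<L$. The function $I_g-I_{g'}-I_{g-g'}$ vanishes on half of this disc, and hence everywhere in the disc outside the wedge. Inside the wedge it therefore has the stated boundary values. ∎

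### Proof of Theorem 2

**Step 1: splitting the cocycle.** We may assume that the sectors are narrow, by subdividing them and putting $F_p=0$ on the new overlaps.

Let $\theta$ range over a short closed interval $J$. Choose a ray inside each $V_p$, never parallel to $\partial\mathbb H_\theta$ for $\theta\in J$. The interiors of finitely many such intervals cover all directions, so the constants below are uniform in $\theta$.

Number the rays meeting $\mathbb H_\theta$ as $\ell_1,\dots,\ell_N$. They divide $\mathbb H_\theta$ into regions $W_q\subset E_q$, for $0\le q\le N$. Take $\eta_p\in\ell_p$ with $\operatorname{Re}(e^{i\theta}\eta_p)=1$, and put $v_p(\mu)=\operatorname{Re}(Z_\mu\eta_p)$.

For a series $F$, let $F^+$ consist of the terms with $\operatorname{Im}(e^{-i\theta}Z_\mu)<0$, and let $F^-=F-F^+$. Put $s=\operatorname{Re}(e^{i\theta}\eta)$. Moving $\eta$ parallel to $\partial\mathbb H_\theta$ shows that
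$$\operatorname{Re}(Z_\mu\eta)\ge s\,v_p(\mu) \tag{3}$$
for $+$ terms counterclockwise of $\ell_p$, and for $-$ terms clockwise of $\ell_p$.

Fix $c$ from (A1). Let $\mathcal N_p$ be the Banach algebra of series supported in $\{\mu\ne0:v_p(\mu)\ge c|\mu|\}$, with norm $\sum|c_\mu|e^{-Rv_p(\mu)}$. Additive maps are normed by the supremum over $\mathcal I$. We solve
$$\Delta_p=\kappa_{p-1}^*F_p,\qquad \kappa_q=\sum_{p\le q}\Delta_p^+-\sum_{p>q}\Delta_p^- \tag{4}$$
for additive maps $\Delta_p:\Gamma\to\mathcal N_p$. Note that $\kappa_p-\kappa_{p-1}=\Delta_p$.

By (3), both $\kappa_{p-1}$ and $\kappa_p$ take values in $\mathcal N_p$, with norm at most $\sum\|\Delta_{p'}\|$. On the set where this sum is at most $1$, the norm and Lipschitz constant of $\Delta\mapsto\kappa_{p-1}^*F_p$ are bounded by
$$\sup_{\alpha\in\mathcal I}\sum_\mu|c_{p,\alpha,\mu}|\,|\mu|\,e^{|\mu|-Rv_p(\mu)},$$
where $c_{p,\alpha,\mu}$ are the coefficients of $F_p(\alpha)$. This tends to zero as $R\to\infty$. So (4) is solved by iteration from zero.

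Each iteration improves the agreement of successive iterates by at least $c$ in the valuations $v_p$. Terms with $|\mu|\le L$ are therefore determined after boundedly many iterations. Each iteration uses finitely many input terms to produce them. Thus, for fixed $\gamma$ and $L$, only finitely many $\mu$ with $|\mu|\le L$ occur in $\kappa_q(\gamma)$, *even as $\theta$ varies in $J$*.

**Step 2: gluing over the half-plane.** For $\eta\in W_q$, solve
$$f_q(\eta)=f+\kappa_q(X),\qquad X^\mu=e^{-Z_\mu\eta+f(\mu)}, \tag{5}$$
for $f$ in the ball $\sup_\alpha|f(\alpha)|\le M_0+1$. By (3), the term $\kappa_q(X)$ and its Lipschitz constant are $O(e^{-cs})$. For large $s$ there is a unique solution, and it is holomorphic in $\eta$.

On $\ell_p$, a solution for $q=p-1$ satisfies
$$\Delta_p(X)=F_p(X_{p-1})=f_p-f_{p-1}.$$
It is therefore also the solution for $q=p$. By Morera's theorem, the solutions glue to a bounded holomorphic function $f^\theta$ on $\mathbb H_\theta$, with
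$$f^\theta-f_q=O(e^{-cs})\quad\text{on }W_q. \tag{6}$$
Put $X_\theta^\mu=e^{-Z_\mu\eta+f^\theta(\mu)}$ and $g^\theta=P(f^\theta(\gamma_1),\dots,f^\theta(\gamma_k))$. For large $R$, the functions $g^\theta$ are bounded uniformly in $\theta$.

**Step 3: changing direction.** Let $\theta<\theta'$ lie in $J$, and denote the data for $\theta'$ by primes. Solve
$$S+S^*\kappa'_q=\kappa_q$$
by the same kind of iteration, in the algebra attached to either ray bounding $W_q$. The iterates do not depend on that choice.

The solution is also independent of $q$. Indeed, if it solves the equation for $q=p-1$, then
$$S+S^*\kappa_p'=\kappa_{p-1}+(S+S^*\kappa_{p-1}')^*F_p=\kappa_p .$$

Take $q=N$. The exponents of $\kappa_N$ and $\kappa_N'$ have $Z_\mu$ in the half-plane $\operatorname{Re}(Z_\mu\eta_N)>0$, which contains $e^{i\theta}$ and $e^{i\theta'}$. Their arguments are less than $\theta$ and $\theta'$ respectively. So all exponents of $S$ satisfy $\operatorname{Im}(e^{-i\theta'}Z_\mu)<0$. Taking $q=0$ gives $\operatorname{Im}(e^{-i\theta}Z_\mu)\ge0$ in the same way.

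Uniqueness in (5) now yields, along $e^{-i\theta}\mathbb R_+$,
$$f^{\theta'}=f^\theta+S(X_\theta),\qquad\text{with }\theta\le\arg Z_\mu<\theta'\text{ for every exponent of }S. \tag{7}$$

Let $\Omega$ be the set of all $Z_\mu$ occurring in the series $e^{S(\gamma_l)}-1$, for all $l,\theta,\theta'$ and all the intervals $J$. The finiteness argument of Step 1 applies to $S$, so $\Omega$ is closed and discrete. Its elements have modulus at least a constant $c_1>0$ independent of $g$. We take $c_1\le c$.

**Step 4: (R2) and (R3).** On the sector $\arg\xi\in J$, define $\Phi$ to equal $\Phi_{g^\theta}$ on the ray of direction $\theta$.

Suppose that no $\omega\in\Omega$ with $|\omega|\le L$ has argument in $[\theta,\theta')$. By (7), Lemma 3 applies with radius $L\cos(\theta'-\theta)$. It also applies with any intermediate direction in place of $\theta'$. The resulting holomorphic functions agree, because they have the same boundary values on the ray $\theta$. Hence they equal $\Phi$. This shows that $\Phi$ is holomorphic off the cuts.

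If two intervals contain $\theta$, their functions $g^\theta$ differ by $O(e^{-cs})$, by (2) and (6). Shifting the line of integration shows that their functions $\Phi$ agree for $|\xi|<c$. They therefore agree off the cuts, by analytic continuation. We obtain one function $\Phi=\Phi[g]$. It is bounded near $0$, and so is holomorphic on $|\xi|<c_1$.

The function $g^\theta/\eta$ belongs to the Hardy space $H^2(\mathbb H_\theta)$, with norm bounded uniformly in $\theta$. The Paley–Wiener theorem gives
$$g^\theta=\eta\int_0^{e^{i\theta}\infty}e^{-\xi\eta}\Phi_{g^\theta}'(\xi)\,d\xi,\qquad \int_0^\infty|\Phi'_{g^\theta}(se^{i\theta})|^2e^{-2Rs}ds\le M.$$
By Watson's lemma and (6), the sectorial functions have a common expansion $\hat g$ with $\mathcal B\hat g=\Phi'$.

On a cut, $\Phi_{g^\theta}$ is the boundary value $\Phi^-$ from the clockwise side. This follows from Lemma 3 applied to a thin wedge ending at $\theta$. Properties (R2) and (R3) follow.

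**Step 5: (R1).** Fix a cut of direction $\theta$ and a number $L$. Choose $\theta'>\theta$ so close that the points of $\Omega$ with modulus at most $2L$ and argument in $[\theta,\theta']$ all lie on the ray $\theta$. Taylor expansion of $P$ in (7) gives
$$g^{\theta'}=g^\theta+\sum_\omega e^{-\omega\eta}g_\omega^\theta+O(e^{-L|\eta|})\quad\text{along }e^{-i\theta}\mathbb R_+ .$$
The sum is finite, with $\arg\omega=\theta$ and $|\omega|\ge c_1$. Each $g_\omega$ is again a holomorphic function of finitely many $f(\gamma)$.

Apply Lemma 3 to $g^\theta+\sum e^{-\omega\eta}g^\theta_\omega$ and $g^{\theta'}$. We find that $\Phi$ has a continuous boundary value $\Phi^+$ from the counterclockwise side, and that for $|\xi|<L$
$$\Phi^+[g](\xi)-\Phi^-[g](\xi)=\sum_{\omega\in(0,\xi)}\Phi^-[g_\omega](\xi-\omega). \tag{8}$$

We prove the following statement by induction on $L$, in steps of $c_1$.

> For each $g$ there is a finite set $\mathcal S(g,L)$ such that, at each $\xi_0\notin\mathcal S(g,L)$ with $|\xi_0|<L$, each one-sided determination of $\Phi[g]$ extends to a holomorphic germ. This germ continues along every polygonal path of length less than $L-|\xi_0|$ that avoids $\mathcal S(g,L)$.

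The statement holds for $L=c_1$. Assume it for $L$. Only finitely many cuts meet the disc of radius $L+c_1$. Let $\mathcal S(g,L+c_1)$ consist of the points $\omega$ occurring in (8) for these cuts, together with the sets $\omega+\mathcal S(g_\omega,L)$.

Let $\xi_1$ be any other point of a cut in this disc. We have $|\xi_1-\omega|\le|\xi_1|-c_1$ for $\omega\in(0,\xi_1)$. So the right side of (8) is a holomorphic germ at $\xi_1$, and it continues along all permitted paths of length less than $L+c_1-|\xi_1|$. By Morera's theorem, $\Phi[g]$ continues across the cut as $\Phi[g]$ plus or minus this germ.

A path from $\xi_0$ that reaches $\xi_1$ has used length at least $|\xi_1|-|\xi_0|$. The added germ therefore continues along the rest of the path. A polygonal path crosses the cuts finitely often, so the induction is complete.

**Step 6: location of the singularities.** Let $\mathcal M$ be invariant. For $\gamma\in\mathcal M$, put $U_q=e^{\kappa_q(\gamma)}$. The series $U_N-1$ has only $+$ terms, and $U_0-1$ has only $-$ terms. Hence
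$$U_q=1+\sum_{p\le q}(U_p-U_{p-1})^+-\sum_{p>q}(U_p-U_{p-1})^- .$$
Also, by (4),
$$X^\gamma(U_p-U_{p-1})=\kappa_{p-1}^*(F_p^*X^\gamma-X^\gamma).$$

Suppose that, for all $\gamma\in\mathcal M$ and all $p$, each exponent $\mu$ of $U_p-U_{p-1}$ with $v_p(\mu)<L$ satisfies $\gamma+\mu\in\mathcal M$. This is vacuous for $L=c$. By the first identity and (3), the same holds for $U_{p-1}$. The second identity then gives the supposition with $L+c$ in place of $L$.

Thus $\kappa_q^*X^\gamma$ is supported in $\mathcal M$. The same induction, applied to
$$S^*X^\gamma=\kappa_q^*X^\gamma-S^*\big((\kappa_q')^*X^\gamma-X^\gamma\big),$$
shows that $S^*X^\gamma$ is supported in $\mathcal M$. This gives the stated inclusion for $\Omega$. ∎

## 3. Sectorial frames for the differential system

Remove a coordinate disc $|x|<r$ around each turning point, and call the remaining surface $K$. Take $r$ small enough that $\wp$ lies over the interior of $K$. Measure lengths on $K$ by $\max_{i,j}|\lambda_i-\lambda_j|$.

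We choose three small constants in order: $r$, then $\sigma$, then $\rho$.

### 3.1 Heights

Let $\tilde K\to K$ be the covering whose points are $\mathbf x=(x,i,j)$, where $i\ne j$ are sheets over $x$. For a direction $\vartheta$ of $\eta$, the function
$$\zeta=e^{i\vartheta}\int(\lambda_j-\lambda_i)$$
is a local coordinate on $\tilde K$. We call $h=\operatorname{Re}\zeta$ the *height*. It is defined locally up to a constant. By (H2), the metric $|d\zeta|$ is uniformly comparable with the metric on $K$.

By (H1), the part of $\Sigma$ over a disc around a turning point is a disjoint union of discs, which we call *blocks*. On a block of degree $k$,
$$\lambda=(b+b'x^{1/k}+\cdots)\,dx .$$
Different blocks have different constants $b$, and $b'\ne0$ if $k\ge2$.

Normalize $h$ by integrating from $0$, and put $x=re^{i\phi}$. As $r\to0$, the following limits hold with derivatives, uniformly in $\vartheta$.

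* If $i$ and $j$ lie in different blocks, $h/r$ tends to $\operatorname{Re}\big(e^{i(\vartheta+\phi)}(b_j-b_i)\big)$.
* If they lie in the same block, a positive multiple of $h/r^{1+1/k}$ tends to $H_i-H_j$. Here $H=-\cos\frac{(k+1)\phi}{k}$ on the $k$-fold cover of the circle, for a suitable origin of $\phi$, and $H_i$ is its value on sheet $i$.

Fix $r$ so small that the critical points of $h$ on $\partial\tilde K$ are nondegenerate and close to those of these limits. The leading terms are homogeneous of positive degree. So we can also arrange that the gradient of $h$ points into $\tilde K$ at each boundary maximum.

### 3.2 Local diagonalization

Every point of $K$ is the centre of a coordinate disc $|w|<1$, free of turning points, on which (1) takes the form
$$Y'+(\eta\Lambda+B)Y=0$$
in a holomorphic eigenbasis. The matrices $\Lambda$ and $B$ are uniformly bounded, and the diagonal entries of $\Lambda$ are uniformly separated. The eigenbases of overlapping charts differ by uniformly bounded factors.

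Away from $D$ this follows from compactness. Near $D$, use (H2) and take $w$ to be an affine function of $z^{-d}$, or of $\log z$ if $d=0$. At each point we use the eigenbasis of its own chart.

Let $G=I+\Xi$ with $\Xi$ off-diagonal. The change of basis $G$ reduces the coefficient matrix to $\eta\Lambda+\operatorname{diag}(BG)$ precisely when
$$\Xi_{ij}'+\eta(\Lambda_i-\Lambda_j)\Xi_{ij}=\big(G\operatorname{diag}(BG)-BG\big)_{ij}. \tag{9}$$
The following lemma is classical in substance; compare [Si].

**Lemma 4.** For each chart and each $\vartheta$, equation (9) has a holomorphic solution $\Xi=O(1/\eta)$ on a smaller disc and a sector around $\vartheta$. The solution is asymptotic to the formal solution. Two such solutions with nearby centres differ at either centre by $O(e^{-6\sigma|\eta|})$ on their common sector. The sizes of the domains, the bounds, and $\sigma>0$ are uniform.

*Proof.* Choose a complex direction $d_0$ for which all $|\operatorname{Re}(e^{i\vartheta}d_0(\Lambda_i-\Lambda_j)(0))|$ are at least $c$. Take a small thin rhombus whose long diagonal has this direction.

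Integrate the $(i,j)$ equation along segments from the end of the diagonal at which $\operatorname{Re}\eta\int(\Lambda_i-\Lambda_j)$ is smaller. The integral operator has norm $O(1/|\eta|)$, so a contraction gives the solution. Solving (9) for its undifferentiated term on the left, and using Cauchy's estimates repeatedly, gives the asymptotic expansion.

The difference $\delta$ of two solutions satisfies
$$\delta_{ij}'+\eta(\Lambda_i-\Lambda_j)\delta_{ij}=O(\|\delta\|).$$
Integrate each equation over a segment of length $M/|\eta|$ in its direction of decay. For large $M$ and $|\eta|$, the supremum of $\|\delta\|$ on a disc is at most half its supremum on the disc with radius larger by $M/|\eta|$. Iterating a number of times proportional to $|\eta|$ proves the last estimate. ∎

### 3.3 Edges and steps

An *edge* is any piecewise smooth oriented path in $K$ of length at most $\rho$. Divide each boundary circle by *marked points* into *arcs* of length between $\rho/2$ and $\rho$.

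Fix $\vartheta$. Within distance $O(\rho)$ of each maximum of $h$ on $\partial\tilde K$, choose a lifted marked point, called an *exit*. Within distance $O(\rho)$ of each minimum, choose a lifted arc, called a *source*. Choose different sources over different arcs.

Fix $\rho'=c\rho$ so that segments of $\zeta$-length $\rho'$ have length at most $\rho/2$ in $K$. To each $\mathbf x\in\tilde K$ assign a lifted edge starting there, called its *step*:

* At a marked point other than an exit, take the arc leading away from the neighbouring source and towards the neighbouring exit.
* At an exit, follow the gradient of $h$ for $\zeta$-length $\rho'$.
* At any other point, follow the gradient for $\zeta$-length $\rho'$. If this meets the boundary, stop at the first contact and continue along the boundary to the nearest marked point.

Successive steps form the *orbit* of $\mathbf x$. No continuity in $\mathbf x$ is required.

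**Lemma 5.** For small $\rho$, the following statements hold uniformly.

1. Every orbit gains height at least $3\rho$ within $O(\rho^{-1/2})$ steps.
2. Every lifted edge, starting at $\mathbf x$, is the first edge of a loop of $O(\rho^{-1/2})$ edges lying over one chart. Each other edge of the loop is a step, a reversed step, an arc, or an edge starting at height at least $h(\mathbf x)+\rho$.

*Proof.* (1) After boundedly many steps, the orbit either has gained $3\rho$ or has reached a marked point with loss $O(\rho)$. It then follows the boundary.

The boundary critical points are nondegenerate, so travelling a distance $l$ gains at least $cl^2-O(\rho)$. Within distance $O(\sqrt\rho)$, the orbit therefore either makes the required gain or reaches an exit.

The gradient line from an exit stays in the interior for a length independent of $\rho$. So boundedly many further steps suffice.

(2) Follow the orbits of both endpoints as in (1). They reach two points of height at least $h(\mathbf x)+2\rho$, at distance $O(\sqrt\rho)$ from each other. Join these points by a straight segment in the coordinate $\zeta$. The same height bound holds along the segment.

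If the segment enters a removed disc, replace the part between its first and last boundary contacts by a short boundary path. Take this path to consist of whole arcs and two end pieces of length at most $\rho/2$. The end pieces start at height at least $h(\mathbf x)+\rho$.

Subdivide the straight parts into edges. The resulting loop has length $O(\sqrt\rho)$, so it lies over one chart. ∎

We work in the sector $|\arg\eta-\vartheta|\le\rho$. Fix $\rho$ so small that the paths in Lemma 5 have length at most $\sigma/10$. On these paths, replacing $\vartheta$ by $\arg\eta$ changes height differences by $O(\rho^{3/2})$. We require this change to be less than $\rho/2$.

### 3.4 Fixing the frames

Let $G_x$, for $x\in K$, be frames close to the identity in the chosen eigenbases. For an edge $e$ from $x$ to $x'$, let $\mathcal P_e$ be parallel transport for (1). Write
$$T(e)=G_{x'}^{-1}\mathcal P_eG_x=t(e)\big(I+u(e)\big),$$
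with $t(e)$ diagonal and $u(e)$ off-diagonal. Sheets are identified along paths by continuation.

Given a path of edges from $x$ and a matrix $Y$ attached to one of its vertices, put $\tilde Y=t^{-1}Yt$. Here $t$ is the product of the $t(e)$ from $x$ to that vertex. We regard $u(e)$ as attached to the initial point of $e$. Then
$$T(e_l)\cdots T(e_1)=t(e_l)\cdots t(e_1)\,\big(I+\tilde u(e_l)\big)\cdots\big(I+\tilde u(e_1)\big). \tag{10}$$

For all frames below, $t_i(e)$ equals $e^{-\eta\int_e\lambda_i}$ times a function bounded above and away from zero. Over $l$ edges we therefore have
$$|\tilde Y_{ij}|\le M^l e^{-|\eta|\,\Delta h}\,|Y_{ij}|, \tag{11}$$
where $\Delta h$ is the height gained for the pair $(i,j)$ and the direction $\arg\eta$.

Let $G_x^0$ be the frame of Lemma 4 at the centre $x$. Comparing the local solutions at the two ends of an edge gives $u(e)=O(e^{-6\sigma|\eta|})$ for these frames.

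**Lemma 6.** There are frames $G_x=G_x^0(I+O(e^{-5\sigma|\eta|}))$, holomorphic in $\eta$, such that
$$u_{ij}(e)=0\quad\text{whenever $e$ is the step of }(x,i,j). \tag{12}$$
For these frames, $u(e)=O(e^{-4\sigma|\eta|})$ uniformly over all edges.

*Proof.* Replace $G_x^0$ by $G_x^0(I+m_x)$, with $m_x$ off-diagonal. The new transport matrix is
$$t(e)\,(I+\tilde m_{x'})^{-1}\big(I+u(e)\big)(I+m_x). \tag{13}$$
Multiply by $\det(I+m_{x'})$. Condition (12) becomes the polynomial equation
$$m_{x,ij}=\tilde m_{x',ij}-u_{ij}(e)+\big(\text{terms of degree}\ge2\text{ in }m_x,\tilde m_{x'},u(e)\big), \tag{14}$$
where $e$ is the step of $(x,i,j)$.

Let $\mathcal L$ be the operator $m\mapsto(\tilde m_{x',ij})$ on bounded functions on $\tilde K$. Divide each orbit into the successive pieces given by Lemma 5(1). By (11), the series $\sum\mathcal L^l$ converges for large $|\eta|$, with norm $O(e^{\sigma|\eta|/5})$.

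After applying $(1-\mathcal L)^{-1}$, equation (14) is a contraction on the ball of radius $e^{-5\sigma|\eta|}$. The last estimate follows from (13). ∎

## 4. The transport around a turning point

Write $x^{(i)}$ for the point of $\Sigma$ over $x$ on sheet $i$. For an integral combination $\mu$ of edges lifted to $\Sigma$, let $X^\mu$ be the corresponding Laurent monomial in the $t_i(e)$.

**Lemma 7.** Take the frames of Lemma 6. On an arc $e$ starting at $x$, in either orientation, each $u_{ij}(e)$ is either zero or a constant multiple of a monomial $X^\mu$ with $\partial\mu=x^{(i)}-x^{(j)}$. The constants are independent of $\eta$.

*Proof.* **Only sources contribute.** Every lifted arc other than a source is a step in one of its two orientations. For each such pair $(i,j)$, condition (12) says that $u_{ij}=0$ or $((I+u)^{-1})_{ij}=0$.

An arc carries at most one source. Let $u'$ be $u$ with that entry deleted. Since $E_{ij}^2=0$ for an off-diagonal matrix unit, we have $u^2=O(\|u\|\|u'\|)$. The identity
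$$(I+u)^{-1}=I-u+u^2(I+u)^{-1}$$
then gives $\|u'\|=O(\|u\|\|u'\|)$. Hence $u'=0$.

The system is holomorphic across the removed disc. Each frame on its boundary therefore defines a basis of one fixed solution space. Go once counterclockwise around the circle, rescaling the bases to remove the factors $t(e)$. The basis changes only at sources, by right multiplication with matrices $I+sE_{ij}$. We place each jump at a generic point of its arc.

The product of these matrices is a monomial matrix $P$ that permutes each block cyclically.

**Sources between different blocks contribute nothing.** Choose the starting diameter away from the limiting positions of these sources. By §3.1, the blocks can be ordered so that these sources are block upper triangular on the first half-circle and block lower triangular on the second. Each ordered pair of sheets from different blocks occurs exactly once.

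Move the factors internal to blocks to the right by conjugation. We obtain
$$N_+N_-A_0=P,$$
where $A_0$ is block diagonal and $N_\pm$ are upper and lower block unipotent. Thus $N_+N_-$ is block diagonal. This forces $N_+=N_-=I$ and $A_0=P$.

Suppose some factor of $N_+$ is nontrivial. Among the pairs of blocks with such a factor, choose one closest in the ordering. The corresponding block of $N_+$ gives
$$\sum s_{ij}A_{ij}E_{ij}A_{ij}^{-1}=0,$$
where $A_{ij}$ is the product of the preceding internal factors.

The sources in this sum lie in one short angular interval. After a common conjugation, the $A_{ij}$ involve only internal factors from this interval. Each such factor has type $(i',j')$ with $H_{i'}<H_{j'}$ throughout the interval. (Put $H=0$ on blocks of size one.)

Consequently, $A_{ij}E_{ij}A_{ij}^{-1}$ equals $E_{ij}$ plus matrix units with a larger value of the *gap* $H_j-H_i$, measured at a fixed point of the interval. These matrices are linearly independent, which is a contradiction. The same argument applies to $N_-$.

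**Each block is rigid.** Consider a block of size $k\ge2$. Rescale along its lifted circle. Its basis vectors form a piecewise constant function $\psi(\phi)$, and the basis at angle $\phi$ is $(\psi(\phi+2\pi l))_{0\le l<k}$. The block of $A_0=P$ has determinant one, so
$$\psi(\phi+2\pi k)=(-1)^{k-1}\psi(\phi).$$
We show that the multipliers $s$ are determined by the positions and types of the sources.

The minima of $H$ are $\phi_l=2\pi kl/(k+1)$. Put $\chi_l=\psi(\phi_l)$, so that $\chi_{l+k+1}=\pm\chi_l$. Let $W(\phi)$ be the span of the basis vectors at angle $\phi$ whose sheets have smaller $H$ than that of $\psi(\phi)$. A source adds a lower vector to a higher one, so it preserves these spans.

Two distinct sheets with equal $H$ have opposite nonzero slopes. A rising sheet therefore overtakes other sheets and is never overtaken. So $W(\phi)$ increases as $\phi$ moves from $\phi_l$ to either adjacent maximum. Throughout this valley,
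$$\chi_l\equiv\psi(\phi)\pmod{W(\phi)}. \tag{15}$$
At each angle the $k$ sheets lie in distinct valleys. By (15), the corresponding vectors $\chi_l$ form a basis that is unitriangular with respect to the $\psi$ basis.

When one sheet is at the maximum between $\phi_l$ and $\phi_{l+1}$, the others lie in valleys $l+2,\dots,l+k$. Hence $\chi_{l+1},\dots,\chi_{l+k}$ form a basis, and
$$\chi_l-\chi_{l+1}\in\operatorname{span}(\chi_{l+2},\dots,\chi_{l+k}).$$
Since this holds for every $l$, the unique linear relation among $\chi_0,\dots,\chi_k$ is $\sum(-1)^l\chi_l=0$.

Now take two configurations with the same sources, and identify their vector spaces by matching the $\chi_l$. By (15), their bases satisfy $\Psi'=\Psi(I+N)$, where $N_{ij}=0$ unless the gap $H_j-H_i$ is positive. The matrix $N$ is constant between sources. At a source of type $(i',j')$ it changes by
$$I+N\longmapsto(I-sE_{i'j'})(I+N)(I+s'E_{i'j'}).$$
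The gaps at sources are bounded below by some $g_0>0$ depending only on $k$. So the change in any entry $(i,j)\neq(i',j')$ involves only entries whose gaps are smaller by at least $g_0$.

Suppose $N\not\equiv0$. Let $g$ be the infimum of the gaps of its nonzero entries, and choose a nonzero entry with gap less than $g+g_0/2$. Its gap is a sinusoid in $\phi$. The positive arch containing the chosen point has exactly one source of this type, close to its maximum.

Move away from that source. The gap increases by less than $g_0/2$ and then decreases through zero. The entry cannot change on the way, because any change would involve entries with gap less than $g$. But it must vanish when its gap is negative. This contradiction shows that $N=0$ and $s=s'$.

Applying this to two values of $\eta$ shows that the multipliers are constant. Undoing the rescaling multiplies each by the monomial of a chain from $x^{(j)}$ to $x^{(i)}$ on the lifted circle. The reversed orientation follows by inverting $T(e)$. ∎

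## 5. Proof of Theorem 1

### 5.1 The sectorial data

Choose finitely many directions $\vartheta$, and shrink their sectors to a good covering $(E_p)$. Let $G_x^p$ be the frames of Lemma 6. On $V_p$,
$$(G_x^{p-1})^{-1}G_x^p=I+O(e^{-4\sigma|\eta|}).$$
Write the diagonal part of this matrix as $e^{\delta_p}$.

The Cauchy–Heine integrals of the $\delta_p$, as in the classical Ramis–Sibuya theorem [HS, §XI-2], give diagonal matrices $b_p=O(1/\eta)$ on slightly smaller sectors with $b_{p-1}-b_p=\delta_p$. The bounds are uniform in $x$.

Replace $G_x^p$ by $G_x^pe^{b_p}$. This preserves (12), the bound on $u$, and Lemma 7. We now have
$$G_x^p=G_x^{p-1}(I+m_x),\qquad m_x\text{ off-diagonal},\qquad m_x=O(e^{-4\sigma|\eta|}). \tag{16}$$

Fix an invertible matrix $Q$ with no zero entries. Let $\Gamma$ have the following basis:

* all edges lifted to $\Sigma$, with $Z=\int_e\lambda_i$ and $X_p=t_i^p(e)$ for the lift to sheet $i$;
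* symbols $[x,l,j]$, with $Z=0$ and $X_p=(QG_x^p)_{lj}$.

The homomorphism $Z$ is bounded on this basis. The functions $e^{Z_\alpha\eta}X_p^\alpha$ converge uniformly to limits that are independent of $p$ and bounded above and away from zero. Choose uniformly bounded logarithms $f_p(\alpha)$ whose limits are independent of $p$.

It remains to establish (2).

### 5.2 The cocycle is admissible

Work on $V_p$, with $t$, $u$ and $X$ belonging to $E_{p-1}$. We express all entries of $u$ and $m$ as series in $X$.

Assign weight $3\sigma$ to an entry of $u$, weight $2\sigma$ to an entry of $m$, and weight $\operatorname{Re}(Z_\mu\eta)/|\eta|$ to $X^\mu$. Weights add in products.

**Claim.** Each entry of $u$ or $m$ equals a finite sum of terms
$$\text{constant}\times X^\mu\times(\text{a possibly empty product of entries of }u,m).$$
Each term exceeds that entry in weight by at least $\rho/2$, throughout $V_p$. The number of terms, their coefficients, their degrees, and $|\mu|$ are uniformly bounded.

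For $u_{ij}(e)$, take the loop of Lemma 5(2). Its transport is the identity. The $(i,j)$ entry of (10) therefore gives
$$u_{ij}(e)=-\sum_{l\ge2}\tilde u_{ij}(e_l)-\big(\text{products of at least two entries of the }\tilde u(e_l)\big).$$
Each conjugation loses at most $\sigma/10$ in weight, so the products have the required gain. The linear terms are of four kinds.

* If $e_l$ is a step, the term vanishes by (12).
* If $e_l$ is the reverse of a step $e'$, the identity $T(e')T(e_l)=I$ gives $u_{ij}(e_l)=-(\tilde u(e')u(e_l))_{ij}$. This is quadratic.
* If $e_l$ is an arc, Lemma 7 replaces the entry by zero or by a multiple of a monomial. That monomial has weight at least $4\sigma$, since $u=O(e^{-4\sigma|\eta|})$.
* Otherwise $e_l$ starts higher by at least $\rho$, and its conjugating monomial has weight at least $\rho/2$.

For $m_{x,ij}$, use the fact that $G^p$ satisfies (12). This gives (14) along the steps chosen for $E_p$. Iterate (14) along the part of the orbit given by Lemma 5(1).

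The one remaining term linear in $m$ is multiplied by a monomial of weight at least $\rho/2$. The terms linear in $u$ have weight at least $3\sigma-\sigma/10$. The nonlinear terms have weight at least $3\sigma$. This proves the claim.

Now substitute these relations into themselves. At each stage, replace one remaining factor $u$ or $m$ in every unfinished term. After $l$ stages, the coefficients have total modulus at most $M^l$, the exponents satisfy $|\mu|\le Ml$, and the weights have increased by at least $l\rho/2$.

The unfinished terms therefore sum to $O(M^le^{-l\rho|\eta|/2})$. This tends to zero for large $|\eta|$. The terms finished at stage $l$ have weight at least $2\sigma+l\rho/2$, and the same bounds give (A1)–(A3).

Thus the entries of $u$ and $m$ form an admissible family of series. So do the entries of $\tilde m$ conjugated over one edge.

All the relations are homogeneous for the boundary map, if an $(i,j)$ entry attached to $x$ is given degree $x^{(i)}-x^{(j)}$. Hence every exponent in the series for such an entry is a chain satisfying
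$$\partial\mu=x^{(i)}-x^{(j)}. \tag{17}$$

By (13) and (16),
$$\frac{t_j^p(e)}{t_j^{p-1}(e)}=\Big[(I+\tilde m_{x'})^{-1}\big(I+u(e)\big)(I+m_x)\Big]_{jj}, \tag{18}$$
$$X_p^{[x,l,j]}=X_{p-1}^{[x,l,j]}+\sum_{i\ne j}X_{p-1}^{[x,l,i]}\,m_{x,ij}. \tag{19}$$
Divide (19) by $X_{p-1}^{[x,l,j]}$ and take logarithms in both formulas. This gives (2) with $F_p$ admissible, so Theorem 2 applies.

### 5.3 Statements 1 and 2

Subdivide $\wp$ into lifted edges. Write $a=x^{(j)}$ and $a_0=x_0^{(j_0)}$. By Lemmas 4 and 6, the series $\hat A_\wp$ is the asymptotic expansion of
$$e^{f_p(\wp)}\,\frac{\text{column $j$ of }G_x^p}{\nu(\text{column $j_0$ of }G_{x_0}^p)}. \tag{20}$$
The diagonal rescaling in §5.1 cancels from this expression.

Each component of (20) is a holomorphic function of $f_p(\wp)$, the $f_p([x,l,j])$, and the $f_p([x_0,l,j_0])$. It is therefore summably resurgent.

By (17), the right side of (18) involves only cycles. Together with (19), this shows that the following sets are invariant:
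$$\wp+\{\text{cycles}\},\qquad \big\{[x,l,i]+\mu:\ i\text{ a sheet over }x,\ \partial\mu=x^{(i)}-x^{(j)}\big\}.$$
The analogous set for $a_0$ is invariant too. Theorem 2 places the first singularities in $\Pi(a_0)\cup\Pi(a)$.

For closed $\wp$, the Voros symbol is $e^{\hat f(\wp)}$. Only the first invariant set is needed, so its first singularities lie in $\Pi$.

### 5.4 Statement 3

Write locally $A=\sum A_k(x)\hbar^k\,dx$, and identify $\lambda$ with its coefficient. As a formal series in $\xi$, the function $\varphi=\mathcal B\hat A_\wp$ satisfies
$$\partial_x\varphi+(A_0-\lambda)\partial_\xi\varphi+\sum_{k\ge1}A_k\partial_\xi^{1-k}\varphi=0,\qquad (A_0-\lambda)\varphi(x,0)=0. \tag{21}$$
Here $\partial_\xi^{-1}$ denotes integration from $0$.

Fix $x_1$ in the disc and a finite initial segment of the ray. By hypothesis, $\varphi(x_1,\cdot)$ is holomorphic on a convex neighbourhood of the segment. Solve (21) from $x=x_1$ by Picard iteration, using Cauchy's estimate on shrinking convex neighbourhoods. The $l$-th correction is $O((M|x-x_1|)^l)$.

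This gives a solution that is holomorphic near $\{x_1\}$ times the segment. By uniqueness of formal power series solutions, it continues $\varphi$. Thus $\varphi$ is jointly holomorphic, and satisfies (21), along the whole ray.

As $a$ varies in a compact subdisc, the numerators in (20) involve exponents of bounded length and the denominator is fixed. The bounds in Steps 2 and 4 of Theorem 2 are therefore uniform in $a$. So the Laplace integral converges locally uniformly and is holomorphic in $x$. Integrating (21) once in $\xi$ and taking the Laplace transform gives (1). ∎
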